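\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\BCon}{BCon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
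\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{V-stability conditions for pure sheaves on families of projective schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Moduli of sheaves, compactified Jacobians, non-reduced curves.}

\begin{abstract}
Fava, Pagani and Viviani proved that a V-stability condition on a family of reduced curves defines a proper moduli space of rank-$1$ torsion-free sheaves. We remove the hypotheses of reducedness, rank and dimension: V-stability conditions define proper moduli spaces of pure sheaves on the fibres of any projective morphism, in any characteristic.

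In contrast with the reduced rank-$1$ case, these spaces need not be schemes, even for a fixed complex plane curve. We also prove a converse for plane curves and, more generally, for twisted spectral curves of arbitrary multiplicities: every open substack with a proper moduli space over an \'etale open of the Hitchin base comes from a unique V-stability condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to construct proper moduli spaces of sheaves of any rank, on possibly non-reduced projective schemes of any dimension, from combinatorial data that need not come from a slope function.

The model is the theory of compactified Jacobians. On a reduced reducible curve, the stack of rank-$1$ torsion-free sheaves is unbounded, and one looks for open substacks that have a proper good moduli space. The classical ones \cite{OS,Cap,Sim,Est} depend on a polarization. Building on \cite{PT,Viv}, Fava, Pagani and Viviani \cite{FPV1} found that much less is needed. A \emph{V-stability condition} prescribes an integer threshold for each connected subcurve with connected complement, subject to constraints on the partitions of the curve into two or three such subcurves. Their main theorem \cite[Thm.~A]{FPV1} says that the resulting semistable locus has a proper good moduli space, for any family of connected reduced curves. For nodal curves, they showed that one gets exactly the smoothable compactified Jacobians \cite{FPV2,FPV3}. Projectivity in the universal case is studied in \cite{Viv26}.

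These results leave out vector bundles on reducible curves, the non-reduced members of a linear system, the most singular Hitchin fibres, and varieties of higher dimension. In those settings, the constructions of proper moduli spaces known to us, such as \cite{Sim,Lan,GRT,MPT} and \cite[\S7]{AHLH}, use a slope function with the see-saw property. So do Langton's theorem \cite{Langton} and its extensions in \cite[\S2.B]{HL} and \cite[\S16]{BLMNPS}.

\subsection*{The results}

Fix $d\geq 1$, and let $X$ be a projective scheme over an algebraically closed field, with an ample line bundle. The \emph{class} of a coherent sheaf $E$ of dimension at most $d$ is the pair $\cl(E)=([E],P_E)$ formed by its $d$-cycle and its Hilbert polynomial. Fix a class $v=(\beta,P)$ whose cycle has connected support. A class $(\alpha,p)$ is \emph{biconnected} if $\alpha$ and $\beta-\alpha$ are non-zero effective cycles with connected support. We write $\BCon(v)$ for the set of such classes (see Section~\ref{S:pure} for conventions).

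A \textbf{V-stability condition} on $v$ is a function $\sigma:\BCon(v)\to\{-1,0,1\}$ such that:
\begin{itemize}
\item[(V1)] for fixed $\alpha$, the function $p\mapsto\sigma(\alpha,p)$ is non-decreasing, takes the values $-1$ and $1$, and vanishes at most once;
\item[(V2)] whenever $v$ is a sum of two or three biconnected classes, their signs either all vanish or include both $-1$ and $1$.
\end{itemize}
It is \emph{general} if it never vanishes. A pure sheaf of class $v$ is \emph{$\sigma$-semistable} if all its quotients of biconnected class have sign $\geq 0$. If $d=1$ and $\beta$ is the fundamental cycle of a reduced curve, this is the notion of \cite{FPV1} (Lemma~\ref{L:curves}).

For a projective morphism $X\to S$, a \emph{family of classes} $v_t=(\beta_t,P)$ and a \emph{relative V-stability condition} $\sigma=\{\sigma_t\}$ are given on the geometric fibres, compatibly with specialization (Definition~\ref{D:family}). Let $\M$ be the stack of pure sheaves of class $v_t$ on the fibres, and let $\M(\sigma)$ be the semistable locus.

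\begin{theoremalpha}[Theorem \ref{T:main}]\label{ThmA}
Let $X\to S$ be a projective morphism with a relatively ample line bundle, where $S$ is a quasi-separated and locally Noetherian algebraic space. For every family of classes and every relative V-stability condition $\sigma$, the locus $\M(\sigma)\subseteq\M$ is open and of finite type over $S$, and it has an adequate moduli space $M(\sigma)$ which is proper over $S$.

This is a good moduli space if $S$ has characteristic zero, or if the cycles $\beta_t$ are reduced, or if $\sigma$ is general.
\end{theoremalpha}

For a family of reduced curves and $\beta_t=[X_t]$, this is \cite[Thm.~A]{FPV1}, which our proof does not use. Theorem~\ref{ThmA} also applies to $\beta_t=r[X_t]$ for any flat family of connected equidimensional projective schemes, and to linear systems of connected divisors. In positive characteristic, adequate moduli spaces \cite{Alp} are the most one can ask for, since $\GL_r$ occurs as the stabilizer of a closed point already on a smooth curve.

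As in \cite{FPV1}, we check the valuative criteria of \cite{AHLH}. The main difficulty is the existence of limits. There is no slope for Langton's algorithm to decrease, a sheaf has infinitely many saturated subsheaves, and a class need not have a sign at all. We attach two signs to each connected piece of a filtration, and show that they behave well under unions (Lemma~\ref{L:glue}). From them we build a transitive relation on the extensions of a sheaf over a discrete valuation ring. An infinite chain for this relation destabilizes the generic fibre (Proposition~\ref{P:limits}).

Compactified Jacobians of a reduced curve over an algebraically closed field are schemes \cite[Thm.~B]{FPV1}, because they can be compared locally with classical ones. No such comparison exists in the generality of Theorem~\ref{ThmA}.

\begin{theoremalpha}[Theorem \ref{T:nonscheme}]\label{ThmB}
There are a complex plane curve $\beta=2C_1+3C_2+4C_3+6C_4+7C_5+8C_6$ and a general V-stability condition $\sigma$ on $(\beta,0)$ such that the proper algebraic space $M(\sigma)$ is not a scheme. Moreover, $\M(\sigma)$ contains sheaves that are not stable for any numerical polarization.
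\end{theoremalpha}

Non-schematic moduli spaces of bundles on a smooth curve appear in \cite{WZ,FHWZ}, but they are not proper. For the related theory of complete quotients that do not come from a linearization, see \cite{BS,HZ}.

Our last result shows that (V1) and (V2) remain the right axioms for non-reduced curves. Let $C$ be a smooth projective connected curve over an algebraically closed field of characteristic zero. Let $\mathsf L=\omega_C(D)$, with $D$ effective, $\deg D\geq 2$ and $\deg \mathsf L>0$. Let $\mathcal H_n^\chi\to A_n$ be the Hitchin morphism on the stack of \emph{all} $\mathsf L$-twisted Higgs bundles of rank $n$ and Euler characteristic $\chi$, viewed as pure sheaves on spectral curves.

\begin{theoremalpha}[Theorem \ref{T:converse}]\label{ThmC}
Let $S\to A_n$ be \'etale, with $S$ a connected scheme of finite type. Then $\sigma\mapsto\M(\sigma)$ is a bijection from the relative V-stability conditions to the non-empty open substacks of $\M=\mathcal H_n^\chi\times_{A_n}S$ that have a good moduli space proper over $S$.
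\end{theoremalpha}

For $C=\PP^1$ and $\deg D=3$, the space $A_n$ parametrizes the plane curves of degree $n$ that miss a given point. Hence Theorem~\ref{ThmC} applies around every plane curve. It is a counterpart, for arbitrary multiplicities, of the classification for nodal curves in \cite{FPV2,FPV3}.

\subsection*{Open questions}
\begin{enumerate}
\item We prove the converse of Theorem~\ref{ThmA} only in the setting of Theorem~\ref{ThmC}. Does it hold for smoothable moduli of rank-$r$ sheaves on nodal curves whose components have geometric genus at least $2$? For smooth curves, see \cite{FHWZ}.
\item Is there a combinatorial criterion for $M(\sigma)$ to be a scheme?
\end{enumerate}

\subsection*{Outline of the paper}
Section~\ref{S:pure} collects facts on pure sheaves and their specializations. Section~\ref{S:V} contains the combinatorics of V-stability conditions, and Section~\ref{S:ss} applies it to semistable sheaves. Theorems~\ref{ThmA}, \ref{ThmB} and \ref{ThmC} are proved in Sections~\ref{S:moduli}, \ref{S:scheme} and \ref{S:spectral}, respectively.

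\section{Pure sheaves}\label{S:pure}

Let $X$ be projective over $k=\ov k$, with an ample line bundle. Sheaves on $X$ are coherent of dimension at most $d$. A sheaf is \emph{pure} if it has no non-zero subsheaf of dimension $<d$, and $E\subseteq F$ is \emph{saturated} if $F/E$ is pure. A pure sheaf is the direct sum of its parts supported on the connected components of its support. We call these summands its \emph{components}.

Cycles are effective $d$-cycles. A cycle $\alpha$ is \emph{connected} if it is non-zero and its support $|\alpha|$ is connected. A \emph{class} is a pair $a=(\alpha,p)$, where $\alpha$ is a cycle and $p$ is an integer-valued polynomial of the form
$$p(m)=\deg(\alpha)\,m^d/d!+\rho(a)\,m^{d-1}+\cdots.$$
Classes with the same cycle are ordered by the values of $p(m)$ for $m\gg0$. We apply the terminology for cycles and classes to sheaves through $\cl$. For $d=1$ we identify a class with a pair $(\alpha,\chi)$, and the ample line bundle plays no role.

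\subsection{Specializations}

A \emph{trait} is the spectrum $\Delta$ of a complete discrete valuation ring $R$ with algebraically closed residue field. We write $\pi$ for a uniformizer, $K$ for the fraction field, $o$ for the closed point and $\ov\eta$ for the geometric generic point. Every discrete valuation ring has an extension of this kind.

Let $X\to\Delta$ be projective. Taking special fibres of closures, after a finite extension of $R$, gives an additive map $\spe$ from cycles on $X_{\ov\eta}$ to cycles on $X_o$ \cite[\S20.3]{Ful}. We extend it to classes by keeping the polynomial. Then $\spe\cl(\E_{\ov\eta})=\cl(\E_o)$ for every flat family $\E$. By properness and Zariski's connectedness theorem, $\spe$ sends cycles that meet to cycles that meet, and connected cycles to connected cycles. However, disjoint cycles may meet after specialization.

Let $F_K$ be a pure sheaf on $X_K$, viewed as a quasi-coherent sheaf on $X$. A \emph{lattice} is a coherent subsheaf $L\subset F_K$ with $L_K=F_K$. It is \emph{pure} if $L_o=L/\pi L$ is pure, or equivalently if $F_K/L$ has no non-zero coherent subsheaf of dimension $<d$. The intersection of two pure lattices is pure. If $L$ is pure, the pure lattices between $L$ and $\pi^{-1}L$ correspond to the saturated subsheaves of $\pi^{-1}L/L$.

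\begin{lemma}\label{L:hull}
\begin{enumerate}[(i)]
\item Every lattice $L$ lies in a smallest pure lattice $L^+$, and $\dim L^+/L<d$.
\item An increasing chain of pure sheaves with the same cycle, on which $\rho$ is bounded above, is stationary.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $L^+/L$ be the union of the coherent subsheaves of $F_K/L$ of dimension $<d$. We need only show that $L^+$ is coherent. Push forward along a finite morphism from the schematic support of $L$ to $\PP^d_R$. Then $L^+$ is torsion-free and agrees with $L$ in codimension one, so it lies in $L^{\vee\vee}$.

(ii) The sheaves have the same schematic support, which we map finitely to $\PP^d$. The non-decreasing values of $\rho$ lie in $\frac1{d!}\ZZ$, so they stabilize. From then on the sheaves agree in codimension one, and they lie in a common reflexive hull.
\end{proof}

We set $L\vee M:=(L+M)^+$.

\subsection{Isotrivial specializations}

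Filtrations are always finite. A filtered sheaf $F$ specializes to its graded sheaf $\Gr F$. The stack of coherent sheaves is $\Theta$-complete and S-complete, and the unique extensions required by these conditions are explicit \cite[\S7]{AHLH}. This gives the following criteria, which may be checked on traits.

\begin{fact}\label{F:criteria}
Let $\mathcal N$ be a locally closed substack of the stack of coherent sheaves on a projective family $X/S$.
\begin{itemize}
\item[($\Theta$)] Take $L\in\mathcal N(\Delta)$ and a filtration of $L$ with flat graded pieces such that $\Gr L_K\in\mathcal N$. Then $\mathcal N$ is $\Theta$-complete if and only if $\Gr L_o\in\mathcal N$ for all such data.
\item[(S)] Take two lattices $L,L'\in\mathcal N(\Delta)$ in the same sheaf. Filter $L_o$ by the images $F_n$ of $L\cap\pi^nL'$, and $L'_o$ by the images $F'_n$ of $\pi^{-n}L\cap L'$. One has $F_n/F_{n+1}\cong F'_n/F'_{n-1}$. Then $\mathcal N$ is S-complete if and only if $\Gr L_o\cong \Gr L'_o$ lies in $\mathcal N$ for all such data.
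\end{itemize}
\end{fact}

\section{V-stability conditions}\label{S:V}

Fix a class $v=(\beta,P)$ with $\beta$ connected, and a function $\sigma$ satisfying (V1) and (V2). We have $\sigma(v-a)=-\sigma(a)$. If $a$, $b$ and $a+b$ are biconnected, then
\begin{equation}\label{E:sum}
\sigma(a),\sigma(b)\geq0\ \Longrightarrow\ \sigma(a+b)=\max\{\sigma(a),\sigma(b)\},
\end{equation}
and the same holds for $-\sigma$. If $a$ and $a'$ are biconnected with the same cycle, then (V1) gives
\begin{equation}\label{E:order}
\sigma(a)\leq0\leq\sigma(a')\ \Longrightarrow\ a\leq a'.
\end{equation}

\begin{lemma}\label{L:curves}
Let $d=1$ and $v=(\beta,\chi)$. Setting $\s_\alpha:=\min\{c:\sigma(\alpha,c)\geq0\}$ identifies V-stability conditions with integer-valued functions $\s$ on biconnected cycles such that:
\begin{enumerate}[(i)]
\item $\delta_\alpha:=\s_\alpha+\s_{\beta-\alpha}-\chi\in\{0,1\}$;
\item if $\beta=\alpha_1+\alpha_2+\alpha_3$ with $\alpha_i$ biconnected, then $e=\sum\s_{\alpha_i}-\chi$ and $\delta=\sum\delta_{\alpha_i}$ satisfy $e=\delta=0$ or $1\leq e\leq\delta-1$.
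\end{enumerate}
For a reduced curve $\beta$, these are the conditions of \cite[Def.~4.1]{FPV1}.
\end{lemma}
\begin{proof}
Axiom (V1), together with (V2) for pairs, says that (i) holds and that $\sigma(\alpha,c)$ equals $-1$, $\delta_\alpha$ or $1$ according as $c<\s_\alpha$, $c=\s_\alpha$ or $c>\s_\alpha$. Consider the triples $(\alpha_i,c_i)$ with $\sum c_i=\chi$. None has signs that are all $\geq0$ and not all zero exactly when $e\geq1$ or $e=\delta=0$. None has signs that are all $\leq0$ and not all zero exactly when $e\leq\delta-1$ or $e=\delta=0$.
\end{proof}

\begin{example}\label{Ex:classical}
\begin{enumerate}[(i)]
\item For $d=1$, a \emph{numerical polarization} is a real linear function $\psi$ on cycles with $\psi(\beta)=\chi$. The sign of $c-\psi(\alpha)$ is a V-stability condition.
\item For any $d$, the sign of $p-\frac{\deg\alpha}{\deg\beta}P$ is a V-stability condition. It defines Gieseker--Simpson semistability.
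\item Let $\tau$ be a sign function on biconnected \emph{cycles} that satisfies (V2) for $\beta$. Replacing each zero in (ii) by $\tau(\alpha)$ gives a V-stability condition.
\end{enumerate}
\end{example}

\subsection{Signs of connected sets}

A \emph{decomposition} of $v$ is a finite family $(a_i)_{i\in I}$ of connected classes with sum $v$. We make $I$ into a connected graph by joining two indices when the supports of their cycles meet. For $Y\subseteq I$, the class $a_Y:=\sum_{i\in Y}a_i$ is connected or biconnected exactly when $Y$ is. We write $\sigma(Y):=\sigma(a_Y)$ when it is defined.

\begin{definition}\label{D:signs}
Let $Y\subseteq I$ be connected. The connected components $Z$ of $I\setminus Y$ are biconnected. If they all have sign zero (for instance if $Y=I$), we set $\sigma^+(Y)=\sigma^-(Y)=0$. Otherwise we set
$$\sigma^+(Y):=\begin{cases}1&\text{if some }\sigma(Z)=-1,\\-1&\text{if not,}\end{cases}
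\qquad
\sigma^-(Y):=\begin{cases}-1&\text{if some }\sigma(Z)=1,\\1&\text{if not.}\end{cases}$$
\end{definition}

Thus $\sigma^-\leq\sigma^+$, and both equal $\sigma$ on biconnected sets. Moreover, $\sigma^+(Y)\leq0$ means that all $\sigma(Z)\geq0$, and $\sigma^-(Y)\geq0$ means that all $\sigma(Z)\leq0$.

The next lemma is a form of the elimination property for single-element extensions of oriented matroids, due to Las Vergnas (see \cite[\S7.1]{OM}). We prove it directly.

\begin{lemma}\label{L:glue}
Let the connected set $Y$ be the disjoint union of connected sets $Y_1,\dots,Y_r$.
\begin{enumerate}[(i)]
\item If all $\sigma^+(Y_j)\geq0$, then $\sigma^+(Y)\geq\max_j\sigma^+(Y_j)$.
\item If all $\sigma^-(Y_j)\leq0$, then $\sigma^-(Y)\leq\min_j\sigma^-(Y_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The two statements are exchanged by reversing all signs, so we prove (i). Ordering the $Y_j$ so that the partial unions are connected, we reduce to $r=2$. We may assume that $\sigma^+(Y)\leq0$, so that every component of $I\setminus Y$ has sign $\geq0$.

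Let $Y'_j$ be the union of $Y_j$ and the components of $I\setminus Y$ that are adjacent to $Y_j$ only. Let $B_1,\dots,B_n$ be the components adjacent to both. The components of $I\setminus Y_j$ are $I\setminus Y'_j$ and those of $Y'_j\setminus Y_j$, and the latter have sign $\geq0$. Since $\sigma^+(Y_j)\geq0$, it follows that $\sigma(Y'_j)=\sigma^+(Y_j)$.

The sets $C_i=Y'_1\cup B_1\cup\dots\cup B_i$ are biconnected, and $C_n=I\setminus Y'_2$. Repeated use of \eqref{E:sum} gives
$$0\geq-\sigma(Y'_2)=\sigma(C_n)=\max\{\sigma(Y'_1),\sigma(B_1),\dots,\sigma(B_n)\}\geq0.$$
Hence all these signs vanish. In particular $\sigma^+(Y_1)=\sigma^+(Y_2)=0$, so the components of $Y'_j\setminus Y_j$ have sign zero as well. Therefore $\sigma^+(Y)=0$.
\end{proof}

\subsection{V-stability conditions for families}

Let $X\to S$ be as in Theorem~\ref{ThmA}.

\begin{definition}\label{D:family}
A \emph{family of classes} assigns a connected class $v_t=(\beta_t,P)$ to each geometric point $t$ of $S$, compatibly with field extensions, so that $\spe v_{\ov\eta}=v_o$ for every trait $\Delta\to S$.

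A \emph{relative V-stability condition} assigns a V-stability condition $\sigma_t$ on $v_t$ to each $t$, compatibly with field extensions, so that $\sigma_{\ov\eta}(a)=\sigma_o(\spe a)$ for every trait and every $a\in\BCon(v_{\ov\eta})$. It is \emph{general} if every $\sigma_t$ is.
\end{definition}

\begin{lemma}\label{L:constant}
Let $\E$ be a flat family of sheaves over a Noetherian $S$-scheme $T$. Then $T$ is covered by the images of finitely many integral $T$-schemes $T'$ of finite type with the following property. There are $T'$-flat closed subschemes $Z_i\subseteq X_{T'}$, with integral and pairwise distinct geometric fibres, such that $\beta_t$ and $[\E_t]$ are combinations of the $Z_{i,t}$. The coefficients, the incidences among the $Z_{i,t}$, and the function $\sigma_t$ do not depend on the geometric point $t$ of $T'$.
\end{lemma}
\begin{proof}
By Noetherian induction, it suffices to cover a dense open subset of an integral $T$. The irreducible components of the two geometric generic cycles are defined over a finite extension of the function field. Spread them out over some $T'$ with that function field. Shrink $T'$ until they are flat, with integral and distinct geometric fibres and constant incidences. Every other point of $T'$ is joined to the generic point by a trait, so the remaining assertions follow from Definition~\ref{D:family}.
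\end{proof}

\begin{lemma}\label{L:spec}
Let $\Delta\to S$ be a trait and let $(a_i)_{i\in I}$ be a decomposition of $v_{\ov\eta}$, so that $(\spe a_i)_{i\in I}$ is a decomposition of $v_o$. For every $i\in I$,
$$\sigma^+_{\ov\eta}(i)\leq0\Rightarrow\sigma^+_o(i)\leq0\qquad\text{and}\qquad\sigma^-_{\ov\eta}(i)\geq0\Rightarrow\sigma^-_o(i)\geq0.$$
\end{lemma}
\begin{proof}
The special graph is obtained from the generic one by adding edges. So each component of $I\setminus\{i\}$ in the special graph is a union of components in the generic graph. The latter are biconnected in both graphs, with the same sign. If these signs are all $\geq0$, or all $\leq0$, then so is the sign of the union, by Lemma~\ref{L:glue}.
\end{proof}

\section{Semistable sheaves}\label{S:ss}

In this section we work on one geometric fibre. Note that a pure sheaf of class $v$ is semistable if and only if all its biconnected subsheaves have sign $\leq0$. By (V1), it suffices to test the saturated ones.

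Let $F$ be pure of class $v$. A filtration of $F$ is \emph{pure} if its terms are saturated. The components of its graded pieces are its \emph{factors}, and their classes form a decomposition of $v$. If $E\subseteq E'\subseteq F$ are saturated and $e$ is a component of $E'/E$, this filtration defines $\sigma^\pm(e)$.

Refining a pure filtration subdivides each factor into a connected set of factors, and does not change the classes of the components of its complement. Hence $\sigma^\pm(e)$ can be computed in any pure filtration through $E$ and $E'$. In particular, it is unchanged if we shrink $E'$, or enlarge $E$, so that $E'/E=e$. If $F$ is semistable, we get
\begin{equation}\label{E:ss}
\begin{aligned}
\sigma^+(e)&\leq0\quad\text{for each component $e$ of a saturated subsheaf of $F$},\\
\sigma^-(q)&\geq0\quad\text{for each component $q$ of a pure quotient of $F$}.
\end{aligned}
\end{equation}

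\begin{definition}
A subsheaf $E\subseteq F$ is \emph{null} if it is saturated and $\sigma^\pm(e)=0$ for each component $e$ of $E$.
\end{definition}

\begin{lemma}\label{L:bound}
Let $E$ be a subsheaf of a semistable sheaf $F$. Let $(a_i)_{i\in I}$ be any decomposition of $v$, and let $J\subseteq I$ be such that $a_J$ has cycle $[E]$ and $\sigma^-(Y)\geq0$ for every component $Y$ of $J$. Then $\cl(E)\leq a_J$. If equality holds, then $E$ is null.
\end{lemma}
\begin{proof}
The components $e_Y$ of the saturation of $E$ correspond to the components $Y$ of $J$. The components $Q_Z$ of $F/e_Y$ correspond to the components $Z$ of $I\setminus Y$. We have $\sigma(a_Z)\leq0\leq\sigma(Q_Z)$, so $a_Z\leq\cl(Q_Z)$ by \eqref{E:order}. Thus $\cl(e_Y)\leq a_Y$, and we sum over $Y$. Equality forces $E$ to be saturated and $a_Z=\cl(Q_Z)$ for all $Y$ and $Z$. Then every $\sigma(Q_Z)$ vanishes.
\end{proof}

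\begin{corollary}\label{C:bound}
Let $F$ and $F'$ be semistable. Let $E$ be a subsheaf of $F$, and let $Q$ be a quotient of $F'$ with the same cycle. Then $\cl(E)\leq\cl(Q)$, and equality implies that $E$ is null.

In particular, if $\sigma$ is general, every non-zero morphism between semistable sheaves is an isomorphism.
\end{corollary}
\begin{proof}
Let $\ov Q$ be the largest pure quotient of $Q$, so that $\cl(\ov Q)\leq\cl(Q)$. Take the decomposition given by $\ker(F'\to\ov Q)\subseteq F'$, and let $J$ be the set of components of $\ov Q$. Lemma~\ref{L:bound} applies by \eqref{E:ss}.

It follows that the image of a morphism $F'\to F$ is null. If $\sigma$ is general, only $0$ and $F$ are null, and a surjection between sheaves of the same class is an isomorphism.
\end{proof}

\begin{proposition}\label{P:graded}
Let $0=F_0\subseteq\dots\subseteq F_r=F$ be a filtration of a semistable sheaf by null subsheaves. Then $\Gr F$ is semistable.
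\end{proposition}
\begin{proof}
The sheaf $\Gr F=\bigoplus G_n$ is pure. Let $E\subset\Gr F$ be biconnected. Filtering $E$ by the partial sums of the $G_n$, we get a subsheaf $\bigoplus E_n$ of the same class, with $E_n\subseteq G_n$. Saturation does not decrease the sign, so we may assume that $E=\bigoplus E_n$ with each $E_n$ saturated.

Let $e$ be a component of $E_n$, and let $F^e\subseteq F_n$ be its preimage. The component $e'$ of $F^e$ that contains the factor $e$ is made of $e$ and some components of $F_{n-1}$. The latter have $\sigma^+=0$, and $\sigma^+(e')\leq0$ by \eqref{E:ss}. So Lemma~\ref{L:glue}(i) excludes $\sigma^+(e)=1$, and hence $\sigma^-(e)\leq0$.

Now refine the filtration by the preimages of all the $E_n$. The class of $E$ is the sum of the factors $e$ just considered, so $\sigma(E)\leq0$ by Lemma~\ref{L:glue}(ii).
\end{proof}

\section{V-moduli spaces}\label{S:moduli}

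Let $X/S$, $v$ and $\sigma$ be as in Definition~\ref{D:family}. The stack of flat families of pure sheaves with Hilbert polynomial $P$ is open in the stack of coherent sheaves. It is therefore algebraic and locally of finite type over $S$, with affine diagonal. The locus where $[F]=\beta_t$ is constructible by Lemma~\ref{L:constant} and stable under specialization, so it is closed. We let $\M$ be \emph{any} closed substack with this underlying set.

\begin{theorem}\label{T:main}
The semistable locus $\M(\sigma)\subseteq\M$ is open and of finite type over $S$, and it has an adequate moduli space $M(\sigma)$ which is proper over $S$. This moduli space is good if $S$ has characteristic zero, if all the $\beta_t$ are reduced, or if $\sigma$ is general.
\end{theorem}

For a flat family of connected reduced curves and $\beta_t=[X_t]$, the locus above is also open, since $\spe$ is injective on $1$-cycles. So we may take for $\M$ the stack of rank-$1$ torsion-free sheaves, and we recover \cite[Thm.~A]{FPV1} by Lemma~\ref{L:curves}.

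Separated adequate moduli spaces are unique and commute with flat base change \cite{Alp}. The theorem is therefore \'etale local on $S$, and we assume in this section that $S$ is affine and Noetherian.

\begin{proposition}\label{P:open}
The locus $\M(\sigma)$ is open in $\M$ and of finite type over $S$.
\end{proposition}
\begin{proof}
By Lemma~\ref{L:constant} and (V1), there is $c>0$ such that, on every fibre, biconnected classes with $\rho>c$ have sign $1$ and those with $\rho<-c$ have sign $-1$.

Consider a family in $\M$ over a Noetherian scheme. The pure biconnected quotients of sign $-1$ of its fibres have $\rho\leq c$. By Grothendieck's lemma \cite[Lemma~1.7.9]{HL}, they have finitely many Hilbert polynomials. In the corresponding proper Quot schemes, the locus of biconnected quotients of sign $-1$ is constructible by Lemma~\ref{L:constant} and stable under specialization. Its image, which is the non-semistable locus, is therefore closed.

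If $F$ is semistable and $E\subseteq F$ is saturated and connected, then $F/E$ has at most $\deg\beta_t$ components, each with $\rho\geq-c$. Hence $\rho(E)\leq\rho(v)+c\deg\beta_t$. This bounds the slopes of all subsheaves of $F$. Pure sheaves with fixed Hilbert polynomial and bounded maximal slope form a bounded family, in any characteristic \cite[Thm.~4.4]{Lan}.
\end{proof}

\begin{proposition}\label{P:complete}
The stack $\M(\sigma)$ is S-complete and $\Theta$-complete.
\end{proposition}
\begin{proof}
By Proposition~\ref{P:graded}, it is enough to show that the filtrations of $L_o$ in Fact~\ref{F:criteria} have null terms.

In case (S), we have $\cl(F_n)=\cl(L'_o/F'_{n-1})$, so $F_n$ is null by Corollary~\ref{C:bound}.

In case ($\Theta$), let $(a_i)_{i\in I}$ be the decomposition given by the filtration of $L_{\ov\eta}$. Each $a_J$ is the class of both a subsheaf and a quotient of the semistable sheaf $\Gr L_{\ov\eta}$. So all biconnected sets have sign zero, and Lemma~\ref{L:spec} gives $\sigma_o^\pm(i)=0$ for all $i$. By both parts of Lemma~\ref{L:glue}, all biconnected sets of the special graph have sign zero. Thus $\sigma_o^\pm$ vanishes on every connected set. Each term of the filtration of $L_o$ has class $\spe a_J$ for some $J$, so it is null by Lemma~\ref{L:bound}.
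\end{proof}

\subsection{Existence of limits}

Fix a trait $\Delta\to S$ and $F_K\in\M(\sigma)(K)$. Every lattice has special fibre of class $v_o$, and signs refer to $\sigma_o$. We use Langton's elementary modifications \cite{Langton}, but both their choice and the termination argument differ from the classical ones.

\begin{definition}
A \emph{step} is a pair $(L,L')$ of pure lattices with $L\subseteq L'\subseteq\pi^{-1}L$. It is \emph{positive} if $\sigma^+(e)=1$ for every component $e$ of the subsheaf $L'/L$ of $\pi^{-1}L/L$.

For pure lattices $L\subseteq M$, we write $L\preceq M$ if every step $(N,M)$ with $L\subseteq N$ is positive.
\end{definition}

\begin{remark}\label{R:rotate}
Let $L\subseteq N\subseteq N'\subseteq\pi^{-1}L$ be pure lattices. The sheaves $\pi^{-1}L/L$ and $\pi^{-1}N/N$ both have filtrations with graded pieces $N/L$, $N'/N$ and $\pi^{-1}L/N'$. So the signs $\sigma^\pm$ of a component of $N'/N$ can be computed in either sheaf. In particular, if $(L,N)$ and $(N,N')$ are positive, then so is $(L,N')$, by Lemma~\ref{L:glue}(i).
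\end{remark}

\begin{lemma}\label{L:transport}
Let $(L,L')$ be a step, let $M$ be a pure lattice with $M\cap L'=L$, and set $M'=M\vee L'$. If $(L,L')$ is positive, then so is the step $(M,M')$. The converse holds if $M/L$ and $L'/L$ have disjoint supports.
\end{lemma}
\begin{proof}
We have $M'\subseteq\pi^{-1}M$, and $L'/L$ is a subsheaf of $M'/M$ with the same cycle. If $L^e$ is the preimage of a component $e$ of $L'/L$, then $(M\vee L^e)/M$ is the corresponding component of $M'/M$. So we may assume that $L'/L$ is connected.

Set $Q=\pi^{-1}L/L'$ and $T=M/L$, and let $T[\pi]$ be the kernel of $\pi$ on $T$. There is an exact sequence
$$0\to T[\pi]\to Q\to\pi^{-1}M/(M+L')\to T/\pi T\to0.$$
Since $T$ is killed by a power of $\pi$, its support is that of $T[\pi]$, and so lies in the support of $Q$. The sequence thus splits according to the components $Q_j$ of $Q$. Write $T=\bigoplus T_j$ accordingly.

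The sheaves $T_j[\pi]$ and $T_j/\pi T_j$ have the same class. Hence the $j$-th summand of $\pi^{-1}M/(M+L')$ has class $\cl(Q_j)$. Its largest pure quotient is the component $Q'_j$ of $\pi^{-1}M/M'$. So $\cl(Q'_j)\leq\cl(Q_j)$, and the first assertion follows from (V1).

If the supports are disjoint, then $M+L'$ agrees locally with $M$ or with $L'$. It is then already pure, and $\cl(Q'_j)=\cl(Q_j)$.
\end{proof}

\begin{lemma}\label{L:relation}
\begin{enumerate}[(i)]
\item The relation $\preceq$ is transitive.
\item If $L$ is pure and $L_o$ is not semistable, then there is a step $(L,L')$ with $L\preceq L'$ and $L\neq L'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $L\preceq M\preceq M'$, and let $(N,M')$ be a step with $L\subseteq N$. The step $(N\cap M,M)$ is positive because $L\preceq M$. So $(N,N\vee M)$ is positive by Lemma~\ref{L:transport}. The step $(N\vee M,M')$ is positive because $M\preceq M'$. We conclude by Remark~\ref{R:rotate}.

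(ii) The sheaf $\pi^{-1}L/L$ has a saturated biconnected subsheaf of sign $1$. Among its saturated connected subsheaves with $\sigma^-=1$, choose one with minimal cycle, and call it $L'/L$. Let $(N,L')$ be a step with $L\subseteq N$, and let $q$ be a component of $L'/N$. To compute its signs we may work in $\pi^{-1}L/L$ and enlarge $N$ so that $L'/N=q$. By minimality, all components of $N/L$ have $\sigma^-\leq0$. Lemma~\ref{L:glue}(ii) then forces $\sigma^-(q)=1$. Hence $\sigma^+(q)=1$.
\end{proof}

\begin{proposition}\label{P:limits}
The sheaf $F_K$ has a lattice with semistable special fibre.
\end{proposition}
\begin{proof}
Suppose not. Lemmas~\ref{L:hull}(i) and \ref{L:relation} give an infinite sequence of steps $L_0\subsetneq L_1\subsetneq\cdots$ with $L_n\preceq L_m$ for all $n\leq m$. Set $L_\infty=\bigcup L_n$ and consider
$$0\to E_n\to L_n/\pi L_n\to Q_n\to0,$$
where $Q_n$ is the image of $L_n$ in $L_\infty/\pi L_\infty$. For $m\gg n$ it is also the image in $L_m/\pi L_m$, so it is pure. The $Q_n$ increase. After discarding finitely many terms, the cycle $\alpha=[E_n]$ is therefore constant. It is non-zero, since $E_n\supseteq\pi L_{n+1}/\pi L_n$.

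\smallskip
\underline{Step 1:} \emph{there is a chain with $L_n\preceq L_m$ for $n\leq m$, for which $[E_n]$ is constant and connected.}

The sheaf $L_\infty/L_0$ is supported on $|\alpha|$, because the kernel of $\pi$ on it is isomorphic to $E_0$. Choose a connected component $W$ of $|\alpha|$. Let $L'_n$ be the pure lattice that agrees with $L_n$ near $W$ and with $L_0$ away from $W$. For the chain $(L'_n)$, the sheaf $E_n$ is replaced by its component on $W$.

Let $(N,L'_m)$ be a step with $L'_n\subseteq N$. Let $M$ agree with $N$ near $W$ and with $L_m$ away from $W$. Then $(M,L_m)$ is a step with $L_n\subseteq M$, so it is positive. We have $M\cap L'_m=N$ and $M+L'_m=L_m$. The converse in Lemma~\ref{L:transport} shows that $(N,L'_m)$ is positive. Thus $L'_n\preceq L'_m$. From now on we use this chain and drop the primes.

\smallskip
\underline{Step 2:} \emph{$L_\infty/\pi L_\infty$ has a coherent direct summand $Q$ of sign $-1$.}

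Fix $n$, take $m\gg n$, and set $N=L_n\vee\pi L_m$. Then $N/\pi L_m$ is the saturation of $Q_n$ in $L_m/\pi L_m$. The step $(N,L_m)$ is positive, and $L_m/N$ has the connected cycle $\alpha$. So $\pi^{-1}N/L_m\cong N/\pi L_m$ has a component of sign $-1$. By (V1), so does $Q_n$.

Hence there is a connected component $Z$ of $|\beta_o-\alpha|$ such that the component of $Q_n$ on $Z$ has sign $-1$ for infinitely many $n$. These components form an increasing chain, on which $\rho$ is bounded above by (V1). By Lemma~\ref{L:hull}(ii) the chain stabilizes, at a sheaf $Q$. Fix $n$ such that $L_n\to Q$ is surjective.

\smallskip
\underline{Step 3:} \emph{$Q$ destabilizes the generic fibre.}

The sheaf $L_\infty/\pi^jL_\infty$ is flat over $R/\pi^j$ and supported on $|\beta_o-\alpha|$. Its summand $\Q_j$ on $Z$ is an iterated extension of copies of $Q$, so it is coherent. The maps $L_n\to\Q_j$ are surjective by Nakayama's lemma. They define compatible points of a projective Quot scheme over all the $R/\pi^j$. As $R$ is complete, we get a flat quotient $L_n\to\Q$ with $\Q_o=Q$.

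Let $\E$ be its kernel. Purity is open, so $\E_{\ov\eta}$ is saturated in $F_{\ov\eta}$. Its components $e$ satisfy $\sigma^+_{\ov\eta}(e)\leq0$ by \eqref{E:ss}. By Lemma~\ref{L:spec}, they satisfy $\sigma^-_o(e)\leq0$ in the specialized decomposition. There they form a biconnected set, of class $v_o-\cl(Q)$. Lemma~\ref{L:glue}(ii) gives $\sigma_o(v_o-\cl(Q))\leq0$, which contradicts $\sigma_o(Q)=-1$.
\end{proof}

\subsection{Existence of the moduli space}

A Noetherian stack is \emph{locally reductive} if each closed point is hit by an affine \'etale morphism from some $[\Spec A/\GL_N]$ that preserves the stabilizer at a preimage of the point. We use the following result of Alper, Halpern-Leistner and Heinloth.

\begin{fact}[{\cite[Thms.~A and 5.4]{AHLH}}]\label{F:AHLH}
Let $\mathcal N$ be an algebraic stack of finite type over $S$, with affine diagonal.
\begin{enumerate}[(i)]
\item If $\mathcal N$ is locally reductive, $\Theta$-complete and S-complete, then it has a separated adequate moduli space.
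\item $\mathcal N$ has a separated good moduli space if and only if it is $\Theta$-complete and S-complete and its closed points have linearly reductive stabilizers.
\end{enumerate}
In both cases, the moduli space is proper if and only if $\mathcal N\to S$ satisfies the existence part of the valuative criterion, up to extensions of discrete valuation rings.
\end{fact}

Local reductivity is needed only outside characteristic zero. We combine the Kronecker modules of \cite{AK} with the linear slices used for quivers in \cite{DZ}.

\begin{proposition}\label{P:locred}
Each closed point of $\M(\sigma)$ is represented, over an algebraically closed field $k$, by a sheaf $F=\bigoplus F_i^{\oplus m_i}$ with $\End(F)=\prod\operatorname{Mat}_{m_i}(k)$. The stack $\M(\sigma)$ is locally reductive.
\end{proposition}
\begin{proof}
A closed point of an S-complete stack has geometrically reductive stabilizer \cite[\S3]{AHLH}. If $\mathfrak r$ is the radical of $\End(F)$, then $1+\mathfrak r$ is a smooth connected normal unipotent subgroup of $\Aut(F)$. So $\mathfrak r=0$, which gives the first assertion (compare \cite[\S2]{FHWZ}).

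Embed $X$ in some $\PP^r_S$. For $m\gg n\gg0$, attach to $F$ the Kronecker module
$$\Psi(F)=\big(H^0(F(n))\otimes\operatorname{Sym}^{m-n}\ZZ^{r+1}\to H^0(F(m))\big).$$
By Grothendieck's embedding of the Quot scheme in a Grassmannian, $\Psi$ is an immersion $\M(\sigma)\to[\Rep/G]\times S$. Here $\Rep$ is the affine space over $\ZZ$ of Kronecker modules of the relevant dimensions, and $G$ is a product of two general linear groups. The module $x=\Psi(F)=\bigoplus\Psi(F_i)^{\oplus m_i}$ has stabilizer $H=\prod\GL_{m_i}$.

Choose bases of the $\Psi(F_i)$. They give an embedding $H\subseteq G$ and a block decomposition
$$\Rep=\bigoplus_{i,j}B_{ij}\otimes\Hom(\ZZ^{m_i},\ZZ^{m_j}),$$
both defined over $\ZZ$. The tangent space to the orbit of $x$ has the form $\bigoplus T_{ij}\otimes\Hom(k^{m_i},k^{m_j})$. Choose coordinate sublattices $N_{ij}\subseteq B_{ij}$ such that $N_{ij}\otimes k$ is complementary to $T_{ij}$. This property persists on an open set of choices of bases. On that set, the map that records the images of the $\Psi(F_i)$ in $\bigoplus(B_{ii}/N_{ii})\otimes k$ is smooth, hence open. So we may assume that these images have coordinates algebraic over the prime field. They then come from an \'etale $\ZZ$-algebra $O$ with a map to $k$.

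We obtain an $H$-stable affine subspace $N\subseteq\Rep_O$ through $x$, parallel to $\bigoplus N_{ij}\otimes\Hom(\ZZ^{m_i},\ZZ^{m_j})$. The morphism $G\times^HN\to\Rep$ of smooth $\ZZ$-schemes is bijective on relative tangent spaces at $(1,x)$. Hence $[N/H]\to[\Rep/G]$ is \'etale at $x$, and it preserves the stabilizer there.

Pull it back to $\M(\sigma)$ and remove the non-\'etale locus. This gives an $H$-stable locally closed subscheme $N'\subseteq N\times S$ containing $x$. The point $x$ is fixed by $H$, so it is the unique closed orbit in its geometric fibre over $\Spec\O(N\times S)^H$. Therefore the image of $\ov{N'}\setminus N'$ in this spectrum, which is closed, misses the image of $x$ \cite{Alp}. So some invariant function $f$ vanishes on $\ov{N'}\setminus N'$ and not at $x$. Then $N'_f$ is affine, and $[N'_f/H]\to\M(\sigma)$ is the required chart, since $H$ embeds in a general linear group with affine quotient.
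\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Apply Fact~\ref{F:AHLH}, using Propositions~\ref{P:open}, \ref{P:complete}, \ref{P:limits} and \ref{P:locred}. The stabilizers $\prod\GL_{m_i}$ of closed points are linearly reductive in characteristic zero. They are tori if the $\beta_t$ are reduced, and they equal $\mathbb G_m$ if $\sigma$ is general, by Corollary~\ref{C:bound}.
\end{proof}

\begin{remark}\label{R:general}
If $\sigma$ is general, Corollary~\ref{C:bound} and semicontinuity show that no semistable sheaf on a geometric fibre specializes to another one. So the geometric points of $M(\sigma)$ are the isomorphism classes of semistable sheaves.
\end{remark}

\begin{remark}
There is also a version for disconnected $\beta_t$. Declare every non-zero cycle to be connected, so that $\sigma$ is defined for all $0<\alpha<\beta_t$, every graph is complete, and every non-zero pure sheaf has one component. The proof of Theorem~\ref{T:main} applies without change.
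\end{remark}

\section{Failure of schematicity}\label{S:scheme}

In this section $k=\CC$ and $d=1$. As in Hironaka's example, the obstruction to being a scheme will be a complete curve on which the relevant line bundles have degree zero.

For $b=1,2,3$, consider the degree-zero vector bundles on $\PP^1$
$$\V_b=\O(b)\oplus\O(-1)^{\oplus b},\qquad\V_{b+3}=\O(b)^{\oplus5}\oplus\O(-5)^{\oplus b}.$$
Their ranks form the vector $\beta=(2,3,4,6,7,8)$. The proper non-zero terms of the Harder--Narasimhan filtration of $\V=\bigoplus\V_i$ have rank vectors
$$w_1=(0,0,1,0,0,5),\quad w_2=(0,1,1,0,5,5),\quad w_3=(1,1,1,5,5,5),\quad w_4=(2,3,4,5,5,5),$$
and
\begin{equation}\label{E:relation}
w_1+w_2+2w_3+4w_4=5\beta.
\end{equation}

\begin{lemma}\label{L:tau}
There is a function $\tau:\{\alpha\in\ZZ^6:0\leq\alpha\leq\beta\}\setminus\{0,\beta\}\to\{\pm1\}$ that takes both values on every pair and every triple with sum $\beta$, and such that $\tau(w_j)=-1$ for all $j$.
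\end{lemma}
\begin{proof}
The vectors $\beta$ and $w_j$ lie in the saturated sublattice
$$\Lambda=\{(p_1,\ p_2,\ p_3,\ 5p_1-q,\ 5p_2-2q,\ 5p_3-3q):p_i,q\in\ZZ\},$$
and $\beta$ has $q=4$. Choose a linear map $\theta:\ZZ^6\to\RR$ with kernel $\Lambda$. Outside $\Lambda$, let $\tau$ be the sign of $\theta$. On $\Lambda$, set $\tau=-1$ exactly in the cases
$$(p_1=0,\ p_3\geq1),\qquad(p_1=1,\ p_2\leq1),\qquad(p_1=2,\ p_3=4).$$
Then $\tau(\beta-\alpha)=-\tau(\alpha)$ and $\tau(w_j)=-1$.

Let $\alpha+\alpha'+\alpha''=\beta$. If some term is outside $\Lambda$, then $\theta$ takes both signs. Otherwise, up to order, $(p_1,p_1',p_1'')$ is $(0,0,2)$ or $(1,1,0)$.

In the first case, $\tau(\alpha'')=-1$ if and only if $p_3=p_3'=0$, that is, if and only if $\tau(\alpha)=\tau(\alpha')=1$. So both values occur.

In the second case, $p_2+p_2'\leq3$, so $\tau(\alpha)$ or $\tau(\alpha')$ equals $-1$. Suppose that all three values equal $-1$. The fifth coordinates of $\alpha$ and $\alpha'$ give $q,q'\leq2$, and the fourth coordinate of $\alpha''$ gives $q''\leq0$. Hence $q=q'=2$. The sixth coordinates now give $p_3,p_3'\geq2$. Since $p_3''\geq1$, this contradicts $p_3+p_3'+p_3''=4$.
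\end{proof}

Take a nodal plane curve $C_1\cup\dots\cup C_6$ whose components are rational curves of large degree. Orient its dual graph so that there are at least $\dim\Hom(\V_i,\V_j)$ arrows from $i$ to $j$, for all $i$ and $j$, including $i=j$. We identify $\beta$ with the cycle $\sum\beta_iC_i$. By Example~\ref{Ex:classical}(iii), we get a general V-stability condition on $(\beta,0)$ by letting $\sigma(\alpha,c)$ be the sign of $c$ if $c\neq0$, and $\tau(\alpha)$ if $c=0$. The ambient scheme $X$ may be either $\PP^2$ or the nodal curve.

\begin{theorem}\label{T:nonscheme}
The space $M(\sigma)$ is not a scheme, and $\M(\sigma)$ contains sheaves that are not stable for any numerical polarization.
\end{theorem}
\begin{proof}
\underline{Step 1:} \emph{from representations to sheaves.}
Let $\nu:\coprod\widetilde C_i\to\bigcup C_i$ be the normalization. An arrow $a:i\to j$ is a node, with preimages $x_a\in\widetilde C_i$ and $y_a\in\widetilde C_j$. Choose line bundles $N_i$ on $\widetilde C_i$ such that $\chi(N_i)$ is the number of arrows ending at $i$, and trivialize them at these points. For a representation $V$ of the quiver, set
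$$\Phi(V)=\ker\Big(\bigoplus_i\nu_*N_i\otimes V_i\longrightarrow\bigoplus_{a:i\to j}V_j\Big),\qquad s\longmapsto\big(s(y_a)-V_as(x_a)\big)_a,$$
where the summand indexed by $a$ is a skyscraper sheaf at its node. The map is surjective. So $\Phi$ is exact and works in families, and $\Phi(V)$ is pure with cycle $\sum\dim(V_i)\,C_i$ and $\chi=0$.

Let $E\subseteq\Phi(V)$, and let $E_i\subseteq N_i\otimes V_i$ be the subbundle that $E$ generates generically, of rank $r_i$. Then
$$\chi(E)\leq\sum_i\chi(E_i)-\sum_{a:i\to j}\dim\big(E_j|_{y_a}+V_aE_i|_{x_a}\big)\leq\sum_ir_i\chi(N_i)-\sum_{a:i\to j}r_j=0.$$
A subbundle of a trivial bundle has degree zero only if it is constant. So equality holds exactly when $E=\Phi(W)$ for a subrepresentation $W$. This has two consequences. First, for $V$ of dimension vector $\beta$, the sheaf $\Phi(V)$ is semistable if and only if $\tau=-1$ on all proper non-zero subrepresentations. Second, $\Phi(V)\cong\Phi(V')$ implies $V\cong V'$, as one sees from the graph of an isomorphism in $\Phi(V\oplus V')$.

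\smallskip
\underline{Step 2:} \emph{a complete curve in $M(\sigma)$.}
Assign to the arrows from $i$ to $j$ a spanning set of $\Hom(\V_i,\V_j)$. The fibres $\V|_z$, for $z\in\PP^1$, become representations. The arrows span the image of $\End(\V)$ in $\End(\V|_z)$, which is the algebra of all endomorphisms preserving the Harder--Narasimhan flag. So the proper non-zero subrepresentations are the four terms of this flag. By Lemma~\ref{L:tau}, the sheaf $F_z=\Phi(\V|_z)$ is $\sigma$-semistable.

If $F_z$ were stable for a numerical polarization $\psi$, we would have $\psi(w_j)>0$ for all $j$ and $\psi(\beta)=0$. This contradicts \eqref{E:relation}, and proves the second assertion.

For $z\neq z'$, some element of $\Hom(\O(-1),\O(1))\subset\End(\V_1)$ vanishes at $z$ and not at $z'$. So the representations $\V|_z$ are pairwise non-isomorphic. By Remark~\ref{R:general}, the morphism $\PP^1\to M(\sigma)$, $z\mapsto F_z$, is not constant.

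\smallskip
\underline{Step 3:} \emph{no $F_z$ has an affine neighbourhood.}
Let $\Rep$ be the space of representations of dimension vector $\beta$, and let $\Rep^\sigma$ be the open subset where $\Phi(V)$ is semistable. Suppose that $U\subseteq M(\sigma)$ is an affine open neighbourhood of $F_z$. Since $M(\sigma)$ is separated, the inclusion of the preimage of $U$ into $\Rep^\sigma$ is an affine morphism. Its complement is thus empty or of pure codimension one. Being invariant under $\prod\GL_{\beta_i}$, it is cut out by a semi-invariant polynomial $f$ on $\Rep$.

The polynomial $f$ induces a section of a tensor product of powers of the $\det\V_i$, which is a trivial line bundle on $\PP^1$. This section is non-zero at $z$, so it vanishes nowhere. Hence $\PP^1$ maps into the affine scheme $U$, contradicting Step~2.
\end{proof}

\section{V-moduli spaces for spectral curves}\label{S:spectral}

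Let $C$, $D$ and $\mathsf L$ be as in the introduction, and let $\Sigma$ be the total space of $\mathsf L$. We identify $\mathcal H_n^\chi$ with the stack of pure one-dimensional sheaves on $\Sigma$ with complete support, of rank $n$ over $C$ and Euler characteristic $\chi$ \cite{BNR}. The Hitchin base $A_n=\bigoplus_{i=1}^nH^0(\mathsf L^i)$ parametrizes the complete effective divisors on $\Sigma$ of degree $n$ over $C$, and the Hitchin morphism sends $F$ to $[F]$. Any two such divisors meet, because $\deg\mathsf L>0$. So all non-zero cycles are connected.

Since $\omega_\Sigma$ is the pull-back of $\O(-D)$, Serre duality gives
\begin{equation}\label{E:serre}
\Ext^2(Q,E)^\vee=\Hom(E,Q(-D))\subseteq\Hom(E,Q).
\end{equation}
Over the open locus of pairs $(Q,E)$ where this group vanishes, the extensions of $Q$ by $E$ form a vector bundle stack. In particular, they deform along any deformation of the pair.

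\begin{lemma}\label{L:dense}
Line bundles on smooth spectral curves are dense in $\mathcal H_n^\chi$.
\end{lemma}
\begin{proof}
Let $g_n$ be the arithmetic genus of a spectral curve. By deformation theory, every irreducible component of $\mathcal H^\chi_n$ has dimension at least $n^2\deg\mathsf L=\dim A_n+g_n-1$. The fibres over reduced spectral curves have dimension $g_n-1$, because their singularities are planar \cite[Thm.~8.1]{FPV1}. So a component that meets such a fibre dominates $A_n$. The general spectral curve is smooth by Bertini's theorem, as $\mathsf L$ is globally generated. It remains to deform any $F$ to a sheaf with reduced cycle. We argue by induction on $n$.

If $F$ is a slope-unstable Higgs bundle, its maximal destabilizing subsheaf $E$ satisfies $\Hom(E,F/E)=0$. By induction we can deform $E$ and $F/E$ onto distinct smooth curves, and the extension follows by \eqref{E:serre}.

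If $F$ is slope-semistable and $x\in C$, then $\Ext^2(F,F(-x))^\vee=\Hom(F,F(x-D))=0$, since $\deg D\geq2$. So the morphism $\mathcal H_n^\chi\to[\mathfrak{gl}_n/\GL_n]$ that evaluates the Higgs field at $x$ is smooth at $F$. A general deformation of $F$ then has distinct eigenvalues at $x$, and hence reduced cycle.
\end{proof}

Fix an \'etale morphism $S\to A_n$, with $S$ a connected scheme of finite type. The stack $\M=\mathcal H_n^\chi\times_{A_n}S$ is as in Section~\ref{S:moduli}, for the product of $S$ with a projective completion of $\Sigma$.

\begin{theorem}\label{T:converse}
Every non-empty open substack $\U\subseteq\M$ with a good moduli space proper over $S$ equals $\M(\sigma)$ for a unique relative V-stability condition $\sigma$.
\end{theorem}

Together with Theorem~\ref{T:main}, this proves Theorem~\ref{ThmC}.

\begin{proof}
By Fact~\ref{F:AHLH}, the stack $\U$ is $\Theta$-complete and S-complete, and has limits over traits. We extend traits and fields without further mention. By Lemma~\ref{L:dense} and properness, $\U$ surjects onto $S$. It therefore contains the whole fibre of $\M$ over each smooth curve.

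By Lemma~\ref{L:dense} again, every $G\in\M$ is the special fibre of a lattice in a line bundle on a smooth curve. Some other lattice has special fibre $F\in\U$, and we call $F$ a \emph{replacement} of $G$. Rescaling the lattices gives non-zero maps $F\to G$ and $G\to F$.

For $\mathbf n=(n_1,\dots,n_r)$ with sum $n$, set $S_{\mathbf n}=S\times_{A_n}\prod A_{n_i}$. Its geometric points are the decompositions $\beta_t=\alpha_1+\dots+\alpha_r$ of type $\mathbf n$. It is finite over $S$ and \'etale over $\prod A_{n_i}$. So its connected components are irreducible, and their generic points are nodal curves with $r$ smooth components.

Let $W$ be a component of some $S_{(m,n-m)}$, and let $c\in\ZZ$. Let $\G_{W,c}$ be the stack of pairs $(Q,E)$ of pure sheaves over $W$, with $\chi(Q)=c$ and $\chi(E)=\chi-c$. It is irreducible by Lemma~\ref{L:dense}. Hence so is the stack $\E_{W,c}$ of extensions $0\to E\to F\to Q\to0$ of such pairs with $\Ext^2(Q,E)=0$. In its general member, $F$ is a line bundle on a nodal curve with two components.

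Let $\s_W$ be the least $c$ for which some member of $\E_{W,c}$ has $F\in\U$. It exists because $\U$ is bounded and surjects onto $S$. For a point $(t;\alpha,\beta_t-\alpha)$ of $W$, set $\s_\alpha:=\s_W$. By definition,
\begin{equation}\label{E:threshold}
\chi(Q)\geq\s_{[Q]}\quad\text{for every extension as above with }F\in\U\text{ and }\Ext^2(Q,E)=0.
\end{equation}
The vanishing is automatic if $F$ has reduced cycle.

\smallskip
\underline{Claim 1:} \emph{$\s_\alpha+\s_{\beta_t-\alpha}\geq\chi$. In case of equality, the general member of $\G_{W,\s_W}$ has $E\oplus Q\in\U$.}

We use smoothings with nodes of unequal thickness, an idea from \cite{PT}. Work over the geometric generic point $Y\cup Z$ of $W$, with $\delta$ nodes. Suppose that $\s_Y+\s_Z\leq\chi$, and write $\chi-\s_Y-\s_Z+\delta=e_1+\dots+e_\delta$ with $e_j\geq1$. Set $N=\prod e_j$.

The nodes can be smoothed independently in $S$. Indeed, $A_n$ is the space of sections of the normal bundle of $Y\cup Z$, and the obstruction to prescribing their values at the nodes lies in $H^1(\omega_Y(D))\oplus H^1(\omega_Z(D))=0$. So there is a smoothing over a trait with equation $xy=\pi^{N/e_j}$ at the $j$-th node. On it, $NY$ is a Cartier divisor, and $\O(-NY)$ has degree $-\sum e_j$ on $Z$.

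Let $F$ be a general line bundle with $\chi(F)=\chi$ and $\chi(F|_Y)=\s_Y$. Then $F'=F(-NY)$ is a general line bundle with $\chi(F'|_Z)=\s_Z$. So both lie in $\U$. Extend $F$ to a line bundle $L$ on the smoothing, and apply Fact~\ref{F:criteria}(S) to $L$ and $L(-NY)$. The graded sheaf lies in $\U$, so it is pure. It is therefore $F|_Y\oplus E$, where $E=\ker(F\to F|_Y)$ is a quotient of $F'$. Thus $E=F'|_Z$ and $\chi-\s_Y=\s_Z$. The last assertion follows because $\U$ is open and $\G_{W,\s_W}$ is irreducible.

\smallskip
Any member of $\E_{W,\s_W}$ is joined to the generic one by a trait. So Claim~1 and $\Theta$-completeness give
\begin{equation}\label{E:split}
\text{if }\s_\alpha+\s_{\beta_t-\alpha}=\chi,\text{ then every member of }\E_{W,\s_W}\text{ with }F\in\U\text{ has }E\oplus Q\in\U.
\end{equation}

\smallskip
\underline{Claim 2:} \emph{$\s$ defines a relative V-stability condition $\sigma$.}

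Let $v_t=a_1+\dots+a_r$, with $a_i=(\alpha_i,c_i)$ and $r\in\{2,3\}$. The thresholds are locally constant on $S_{\mathbf n}$, so we may assume that the $\alpha_i$ are distinct smooth curves. Choose line bundles $G_i$ of class $a_i$, and let $F$ be a replacement of $\bigoplus G_i$. There are non-zero maps $F\to G_i$ and $G_j\to F$ for some $i$ and $j$. By \eqref{E:threshold},
\begin{equation}\label{E:some}
c_i\geq\s_{\alpha_i}\qquad\text{and}\qquad\chi-c_j\geq\s_{\beta_t-\alpha_j}.
\end{equation}
For $r=2$ and arbitrary $c_1$, this gives $\s_\alpha+\s_{\beta_t-\alpha}\leq\chi+1$. With Claim~1, we get condition (i) of Lemma~\ref{L:curves}. So $\s$ corresponds to a sign function $\sigma$ that satisfies (V1), and (V2) for pairs. It is compatible with specialization, because $S_{\mathbf n}\to S$ is finite.

For $r=3$, \eqref{E:some} says that the signs are neither all $-1$ nor all $1$. It remains to treat the case $\sigma(a_1)=0$. Join $(G_1,G_2\oplus G_3)$ by a trait to the generic point of $\G_{W,c_1}$, whose direct sum lies in $\U$ by Claim~1. This sum has a limit in $\U$. By $\Theta$-completeness, it has one of the form $F_1\oplus F'$, given by a lattice in each summand. There are non-zero maps in both directions between $F'$ and $G_2\oplus G_3$.

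A non-zero map $F'\to G_j$, with $j\in\{2,3\}$, gives $\sigma(a_j)\geq0$ by \eqref{E:threshold}. If $\sigma(a_j)=0$, the map is surjective. Then \eqref{E:split} shows that $\U$ contains a direct sum of sheaves of classes $a_1,a_2,a_3$, and all three signs vanish by \eqref{E:threshold}. So either all signs vanish or $1$ occurs. In the same way, a non-zero map $G_j\to F'$ gives $\sigma(a_j)\leq0$, with saturated image in case of equality. So either all signs vanish or $-1$ occurs. This proves (V2).

\smallskip
\underline{Claim 3:} \emph{$\U\subseteq\M(\sigma)$.}

Suppose that $F\in\U$ is not semistable. Call a non-zero subsheaf \emph{totally positive} if all its one-dimensional quotients have cycle $<\beta_t$ and sign $1$. A subsheaf of sign $1$ with minimal cycle is totally positive, by \eqref{E:sum} for $-\sigma$. Let $E$ be a maximal totally positive subsheaf.

Let $E'/E\subseteq F/E$ be either zero-dimensional or a quotient of $E$. Then $[E']<\beta_t$, since otherwise $F/E$ would have sign $1$ by (V1). A one-dimensional quotient of $E'$ is an extension of two sheaves, each of which is zero-dimensional or has sign $1$. So it has sign $1$, by (V1) and \eqref{E:sum}. By maximality, $E'=E$. Thus $Q=F/E$ is pure and $\Hom(E,Q)=0$. Now \eqref{E:serre} and \eqref{E:threshold} give $\sigma(Q)\geq0$, which contradicts $\sigma(E)=1$.

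\smallskip
\underline{Claim 4:} \emph{$\U=\M(\sigma)$.}

First let $F\in\U$, and let $E\subset F$ be saturated of sign zero, with quotient $Q$. Then $E\oplus Q$ is semistable by Proposition~\ref{P:graded}. The image $I$ of a map $E\to Q(-D)$ is a quotient of $E\oplus Q$, and $I(D)$ is a subsheaf of it. Corollary~\ref{C:bound} gives $\chi(I(D))\leq\chi(I)$, so $I=0$. Hence $\Ext^2(Q,E)=0$, and $E\oplus Q\in\U$ by \eqref{E:split}.

Now let $G\in\M(\sigma)$, with replacement $F$. By Claim~3 and Proposition~\ref{P:complete}, the sheaves $F$ and $G$ have filtrations with the same semistable graded sheaf $G'$. The proper non-zero terms of the filtration of $F$ have sign zero. Splitting them off one at a time, we get $G'\in\U$. Since $G$ specializes to $G'$ and $\U$ is open, $G\in\U$.

\smallskip
Finally, we prove uniqueness. The thresholds of a relative V-stability condition $\sigma$ are constant on each $W$. On the generic curve $Y\cup Z$, a line bundle $F\in\M$ with $\chi(F|_Y)=\s_Y$ is semistable, because $\chi(F|_Z)=\chi-\s_Y+\delta\geq\s_Z$. So $\s_Y$ is the least value of $\chi(F|_Y)$ on the line bundles in $\M(\sigma)$, and $\M(\sigma)$ determines $\sigma$.
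\end{proof}

\end{document}
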